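# Uniform bounds for finite symmetries and fundamental groups of Calabi–Yau varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite group acting faithfully on a klt Calabi–Yau variety has order bounded in terms of the dimension, modulo translations. Consequently, in each dimension only finitely many groups occur as fundamental groups of Calabi–Yau manifolds. We deduce the effective nilpotency conjecture of Gachet, Liu and Moraga for log canonical Calabi–Yau pairs, with optimal rank and nilpotency class.

## 1. Introduction

We work over $\mathbb C$, with rational boundaries. A *K-trivial variety* is a projective klt variety with $K_X\equiv0$. As in [GLM, BF], $\pi_1^{\rm orb}(X,\Delta)$ is the orbifold fundamental group of $X_{\rm reg}$ with respect to the standard approximation of $\Delta$. *Bounded* means bounded in terms of the dimension alone.

**Theorem A.** For every $n$ there is $C(n)$ such that
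$$[G:G\cap \operatorname{Aut}^0(X)]\le C(n)$$
for every K-trivial variety $X$ of dimension $n$ and every finite group $G\subset\operatorname{Aut}(X)$.

**Theorem B.** Let $(X,\Delta)$ be a projective klt pair of dimension $n$ with standard coefficients and $K_X+\Delta\equiv0$. Then $\pi_1^{\rm orb}(X,\Delta)$ has a normal subgroup $\mathbb Z^{2q}$, with $q\le n$, of index at most $C(n)$. For fixed $n$, only finitely many isomorphism classes of groups occur. The same holds for fundamental groups of compact Kähler $n$-folds with $c_1=0$.

In particular, the finite fundamental groups of Calabi–Yau threefolds have bounded order.

**Theorem C.** For every $n$ there is $k(n)$ with the following property. If $(X,\Delta)$ is a projective lc pair of dimension $n$ with $-(K_X+\Delta)$ nef, then $\pi_1^{\rm orb}(X,\Delta)$ has a normal subgroup of index at most $k(n)$ that is nilpotent of class at most $2$ and generated by $2n$ elements.

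For $K_X+\Delta\equiv0$ this proves [GLM, Conjecture 2]. Abelian varieties and the Heisenberg examples of [GLM] show that the rank and class are optimal.

### Previous results

* Finite groups acting on K3 surfaces have order at most $3840$ [Kon]. In higher dimension, Prokhorov and Shramov [PS1] bound the finite groups acting on a non-uniruled variety of irregularity zero, but their constant depends on the variety. Boundedness of Calabi–Yau threefolds is known only for special classes, such as fibred ones [EFGMS].
* The groups in Theorem B are virtually abelian [FGSW, BF], with no bound on the index. For manifolds, Kapovitch and Wilking [KW] give a nilpotent subgroup of bounded index. This does not bound the order of a finite fundamental group.
* The conjecture of [GLM] is proved there for surfaces. Braun and Figueroa [BF, Theorem 5] obtain a solvable subgroup of bounded index for klt pairs of coregularity at most $2$. The groups in Theorem C were recently shown to be virtually nilpotent [N1], and fundamental groups of special quasi-projective manifolds to be virtually two-step nilpotent [N2]. Neither statement bounds the index.

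### Method and credit

The organising idea is that of [BF]: carry a generalized Calabi–Yau structure through the MMP and the canonical bundle formula, and treat the groups of fibre and base separately. We use it in §6 for fibrations with K-trivial fibres and in §8 for Fano fibrations. When there is no fibration, we use a Wronskian on $X\times X$ (§4).

I recall the idea of using a diagonal quotient and a determinant vanishing along graphs from OpenAI's 2026 work on canonical indices, where it is applied to cyclic index covers by means of Frobenius. I could not consult that work and use no result from it. I claim no novelty for the index and denominator bounds of §5, which I also associate with it. Section 3 follows ideas of [EKL, HK], and Lemma 8.1 is modelled on [Gul].

The proofs use three results from 2026 preprints, stated below as (T1), (T2) and (T7). The case of (T2) that we need is classical for $n\le4$. Result (T7) is used only at the end of §8.

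## 2. Tools

A *fibration* is a dominant rational map with irreducible general fibre. A *0-fibration* is a fibration $Y\dashrightarrow T$ with $0<\dim T<\dim Y$ whose general fibre has Kodaira dimension $0$. We use the equivariant MMP freely, together with the following results.

**(T1)** [FGSW, Theorem 1.3], [HP], [GGK]. A K-trivial variety has a finite quasi-étale cover $A\times\prod Y_i$, where $A$ is abelian, $\pi_1(Y_{i,\rm reg})=1$, and each $Y_i$ is irreducible Calabi–Yau or irreducible symplectic. We call such a factor $Y$ *basic*. It is canonical, $K_Y\sim0$, $\dim Y\ge2$, and $T_Y$ is stable. The algebra $H^*(Y,\mathcal O_Y)$ is generated by one element, of degree $2$ or $\dim Y$.

**(T2)** [OAI]; see also [HL, Theorem 1.1]. A projective klt pair with pseudoeffective log canonical divisor has a good minimal model. We need this only in positive Kodaira dimension.

**(T3)** [Bi2], [PS2, Theorem 4.2]. Terminal Fano varieties of fixed dimension form a bounded family. A finite group acting on a smooth projective rationally connected variety has a subgroup of bounded index with a fixed point.

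**(T4)** [HMX, Theorems 1.3 and 4.2].

* (a) If $(F,R)$ is a projective lc pair with coefficients in a fixed DCC set and $K_F+R$ is big, then $|\lfloor m(K_F+R)\rfloor|$ is birational for some bounded $m$.
* (b) Let $Y$ be projective and klt, and let $D\ge0$ be $\mathbb Q$-Cartier. Suppose $(Y,D)$ is lc at the generic point of a subvariety $F$ and has a unique lc place with centre $F$. Then $(K_Y+D)|_{F^\nu}-K_{F^\nu}$ is pseudoeffective, where $F^\nu$ is the normalization.

**(T5)** [Amb], [Fil]. A contraction from a projective generalized lc (resp. klt) Calabi–Yau pair induces a pair $(W,D_W,\mathbf M)$ of the same kind on its base. The coefficient of a prime divisor in $D_W$ is one minus the lc threshold of its pullback over its generic point.

**(T6)** [Bi1, Lemma 2.48], [Bi3, Theorem 1.7]. Consider projective generalized klt Calabi–Yau pairs $(W,D,\mathbf M)$ of fixed dimension, with coefficients in a fixed DCC set and $p\mathbf M$ b-Cartier for a fixed $p$. They are generalized $\delta$-lc for a fixed $\delta>0$. The rationally connected $W$ among them are bounded up to isomorphism in codimension one.

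**(T7)** [N1, Theorem 1.3]. For $(X,\Delta)$ as in Theorem C, the group $\pi_1^{\rm orb}(X,\Delta)$ is virtually nilpotent.

Every further quasi-étale cover of the product in (T1) has the same form. We may therefore take the cover to correspond to a characteristic subgroup of $\pi_1(X_{\rm reg})$.

**Lemma 2.1.** (a) Every automorphism of $A\times\prod Y_i$, even a semilinear one, is a product map up to a permutation of the $Y_i$.

(b) If $Y$ is basic and $Y\dashrightarrow T$ is dominant with $\dim T<\dim Y$, then $T$ is rationally connected (cf. [KL]).

*Proof.* (a) By stability and the Künneth formula, the endomorphism algebra of the tangent sheaf is $M_{\dim A}(\mathbb C)\times\prod_i\mathbb C$. So its decomposition into the summands coming from the factors is intrinsic, and so are their leaves.

(b) Otherwise the maximal rationally connected fibration of $T$ gives a dominant map from $Y$ to a smooth projective $Z$ with $K_Z$ pseudoeffective and $0<\dim Z<\dim Y$. The pullback of $\Omega_Z$ gives a subsheaf of $\Omega^{[1]}_Y$ of nonnegative slope, contradicting stability. ∎

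## 3. A gap lemma

Let $P$ be an ample line bundle on a normal projective variety $Z$ of dimension $d$. At a very general point $z$, let $\varepsilon$ be the Seshadri constant of $P$, and put
$$\tau=\sup\{\operatorname{ord}_z(s)/k:\ k\ge1,\ 0\ne s\in H^0(Z,kP)\}.$$
Then $\varepsilon^d\le P^d\le\tau^d$.

**Lemma 3.1.** Suppose $Z=Y/\Gamma$, where $\Gamma$ is finite and $Y$ is canonical with $K_Y\sim0$. If $Y$ has no $\Gamma$-equivariant 0-fibration, then $\tau/\varepsilon$ is bounded in terms of $d$.

*Proof.* Fix a countable algebraically closed field of definition $k_0$. Call a point *generic* if it lies on no proper $k_0$-subvariety. The group $\operatorname{Aut}(\mathbb C/k_0)$ is transitive on generic points. For generic $z$, let $\Sigma_t(z)$ be the common zero set of all $s\in H^0(kP)$, $k\ge1$, with $\operatorname{ord}_zs>kt$.

*Step 1: differentiation.* If $z$ and $y\in\Sigma_t(z)$ are generic, then
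$$\operatorname{ord}_ys\ge\operatorname{ord}_zs-kt\qquad\text{for all }s\in H^0(kP).\tag{1}$$

To see this, let $p=\operatorname{ord}_zs$, and let $q$ be the least order at $y$ of a section of order at least $p$ at $z$. These sections form a space defined over $k_0(z)$. So $q$ is attained by $S(z,\cdot)$, where $S$ is a $k_0$-family of sections vanishing to order at least $p$ along the diagonal.

The $k_0$-closure of $(z,y)$ dominates both factors, so both slices through $(z,y)$ are transverse to it. Hence $S(\cdot,y)$ has order $q$ at $z$. A derivative of order $q$ in the first variable then gives a section that is nonzero at $y$ and has order at least $p-q$ at $z$. Thus $p-q\le kt$, proving (1).

It follows that $\Sigma_u(y)\subset\Sigma_{t+u}(z)$.

*Step 2: a gap gives a fibration.* Let $m_0$ bound the integers in (T4a) for standard coefficients (including $1$) in dimensions below $d$. Put $\lambda=1+4m_0d$, and suppose that $\tau>\lambda^d\varepsilon$.

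A curve $C\ni z$ with $P\cdot C<t\operatorname{mult}_zC$ lies in $\Sigma_t(z)$. So $0<\dim_z\Sigma_t(z)<d$ for $\varepsilon<t<\tau$. This dimension is nondecreasing in $t$. Hence it takes the same value $e$ at two points $a$ and $b=\lambda a$ of that interval.

Let $F\ni z$ be an $e$-dimensional component of $\Sigma_a(z)$. It is also a component of $\Sigma_b(z)$. For very general $y\in F$ we have $\Sigma_a(y)\subset\Sigma_b(z)$, so $F$ is the only component of $\Sigma_a(y)$ through $y$.

By transitivity, every generic $y$ lies on a unique component $F_y$ of $\Sigma_a(y)$, which is therefore defined over $k_0(y)$. The rational map $y\mapsto[F_y]$ to the Chow variety is a fibration with fibres $F_y$.

Its Stein factorization on $Y$ is $\Gamma$-equivariant. Let $F'$ be a fibre lying over $F$. Then $\kappa(F')\ge0$ by adjunction on a resolution of $Y$. If $F'$ were not of general type, the relative Iitaka fibration would be an equivariant 0-fibration. So $F'$ is of general type.

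*Step 3: adjunction.* For suitable $k$, the sections of $kP$ of order greater than $kb$ at $z$ cut out $\Sigma_b(z)$. By (1), they vanish to order at least $k(b-a)$ along $F$. Their ideal thus has lc threshold at most $d/(k(b-a))$ at the generic point of $F$.

Pull back to $Y$ and tie-break. This gives $D\sim_{\mathbb Q}\gamma P$, with $\gamma\le2d/(b-a)$, satisfying (T4b) along $F'$. Let $R$ be the branch divisor of the Galois cover $F'^\nu\to F^\nu$, with its standard coefficients. Pushing forward shows that
$$2\gamma P|_{F^\nu}-(K_{F^\nu}+R)$$
is $\mathbb Q$-linearly equivalent to an effective divisor.

Apply (T4a) on a log resolution of $(F^\nu,R)$, adding the reduced exceptional divisor to the boundary. Then $|\lfloor m(K_{F^\nu}+R)\rfloor|$ is birational for some $m\le m_0$, so its $l$-th power separates $l$-jets at a general point $y\in F$. The Seshadri constant of $P|_F$ at $y$ is therefore at least
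$$\frac1{2m\gamma}\ge\frac{b-a}{4m_0d}=a.$$
But $a>\varepsilon$. So for very general $y\in F$ there is a curve $C\ni y$ with $P\cdot C<a\operatorname{mult}_yC$, and it lies in $F_y=F$. This is a contradiction. ∎

## 4. The case without fibrations

**Lemma 4.1.** Let $Y$ be projective and terminal with $K_Y\sim0$, and let $Y\dashrightarrow T$ be a 0-fibration. Let the Weil divisor $M$ on $Y$ be the pullback of a very ample divisor on $T$. Then, for every $j\ge1$, the subspace $H^0(Y,jM)\subset\mathbb C(Y)$ generates the field $\mathbb C(T)$.

*Proof.* Resolve the map, and let $F$ be a general fibre. By terminality, $F$ has an effective canonical divisor whose support contains the restrictions of all exceptional divisors. A function in $H^0(Y,jM)$ has poles on $F$ only along these. It is constant on $F$ because $\kappa(F)=0$, so it lies in $\mathbb C(T)$. The sections pulled back from $T$ generate this field. ∎

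**Proposition 4.2.** Let $X$ be projective and terminal of dimension $n\ge2$, with $K_X\sim0$ and $H^1(X,\mathcal O_X)=0$. Let $G\subset\operatorname{Aut}(X)$ be finite abelian. If $X$ has no $G$-equivariant 0-fibration, then $|G|$ is bounded.

*Proof.* Let $\Gamma=G\times\mathbb Z/2$ act on the terminal variety $X\times X$, with $G$ acting diagonally and $\mathbb Z/2$ exchanging the factors.

*Step 1: $X\times X$ has no $\Gamma$-equivariant 0-fibration.* Suppose it has one, and take $M$ as in Lemma 4.1. A resolution of $X$ has irregularity zero, so $M\sim p_1^*M_1+p_2^*M_2$ and $H^0(M)=H^0(M_1)\otimes H^0(M_2)$. The fibration is therefore a product of two fibrations of $X$. By equivariance, they coincide and are $G$-equivariant. Their fibre $F$ satisfies $\kappa(F\times F)=0$ and $0<\dim F<n$, contrary to the hypothesis.

Choose a very ample $L$ on $X$, pulled back from $X/G$, and put $\ell=L^n$. Take $L$ so positive that $\Omega_X|_C$ is semistable of degree zero on a general complete intersection curve $C\subset X_{\rm reg}$ of members of $|L|$. This is possible by Miyaoka's generic semipositivity theorem.

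The bundle $L\boxtimes L$ descends to an ample $P$ on $Z=(X\times X)/\Gamma$. Below, the $c_i$ depend only on $n$. Lemma 3.1 gives
$$\tau\le c_1\varepsilon,\qquad \tau^{2n}\ge P^{2n}=\binom{2n}{n}\frac{\ell^2}{2|G|}\ge\frac{\ell^2}{|G|}.\tag{2}$$

*Step 2: counting tensors.* Uniformly in $j$, as $t\to\infty$,
$$\dim H^0(X_{\rm reg},S^j\Omega_X(tL))^G\le\binom{j+n-1}{n-1}\Big(\frac{\ell\,t^n}{n!\,|G|}+O(t^{n-1})\Big).\tag{3}$$

First filter all sections by their order $i$ along $C$. The $i$-th graded piece embeds in $\binom{i+n-2}{n-2}$ copies of $H^0(C,S^j\Omega_X((t-i)L))$. By semistability, this space vanishes for $i>t$. For $i\le t$ its dimension is at most $\binom{j+n-1}{n-1}((t-i)\ell+1)$. Summing gives the bound for all sections, without the factor $1/|G|$.

Next choose $u_1,\dots,u_{|G|}\in H^0(t_0L)$ linearly independent over $\mathbb C(X/G)$. By Galois descent, the map $(s_i)\mapsto\sum u_is_i$ is injective on tuples of invariant sections. This gives (3).

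*Step 3: the Wronskian.* Let $k\gg0$, $m=\lfloor k\varepsilon/2\rfloor$ and $r=\binom{m+2n}{2n}$. Choose an $r$-dimensional space $\mathcal W\subset H^0(Z,kP)$ mapping isomorphically onto the $m$-jets at a general point. Since $K_X\sim0$, the determinant of
$$\mathcal W\otimes\mathcal O\longrightarrow J^m\big(k(L\boxtimes L)\big)$$
on the smooth locus extends to a nonzero section $w$ of $kr(L\boxtimes L)$.

Let $\Delta_g$ be the graph of $g\in G$. For very general $x$, the product $\sigma=\prod_g g^*w(x,\cdot)$ is a nonzero invariant section of $kr|G|L$. Its order at $x$ is at least $\sum_g\operatorname{ord}_{\Delta_g}w$. The section $\sigma\boxtimes\sigma$ of $kr|G|P$ has at least this order at a very general point $(x,y)$. By the definition of $\tau$, some $g$ satisfies
$$\operatorname{ord}_{\Delta_g}w\le kr\tau .$$

Choose a basis $s_1,\dots,s_r$ of $\mathcal W$ adapted to the filtration by order along $\Delta_g$. The determinant involves derivatives of order at most $m$, so
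$$\sum_i(\operatorname{ord}_{\Delta_g}s_i-m)\le kr\tau.$$
As $m\le k\tau$, at least $r/2$ of the $s_i$ have order at most $4k\tau$.

Since $G$ is abelian, $\Delta_g\cong X$ is invariant under the diagonal action, and its conormal bundle is equivariantly isomorphic to $\Omega_X$. The leading terms of order $j$ are thus linearly independent invariant sections of $S^j\Omega_X(2kL)$. Sum (3) over $j\le4k\tau$, divide by $k^{2n}$ and let $k\to\infty$. We obtain
$$\varepsilon^{2n}\le c_2\,\tau^n\ell/|G|.$$
By (2), it follows that $\tau^n\le c_3\ell/|G|$, and then that $\ell^2/|G|\le c_3^2\ell^2/|G|^2$. Hence $|G|\le c_3^2$. ∎

## 5. Denominators in the canonical bundle formula

*Throughout §§5–6 we assume Theorem A in dimensions less than $n$.*

**Lemma 5.1.** Let a finite group $G$ act on a projective lc pair $(T,D)$ of dimension less than $n$, with $K_T+D\sim0$. Then the character of $G$ on $H^0(K_T+D)$ has bounded order.

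*Proof.* We use induction on $\dim T$. Take an equivariant resolution and run an equivariant $K$-MMP over $T$. By the negativity lemma, the crepant boundary on the result is effective, and hence reduced. So we may assume that $T$ is terminal.

If $D=0$, apply Theorem A: the abelian variety $\operatorname{Aut}^0(T)$ acts trivially on the volume form.

Otherwise, run an equivariant $K_T$-MMP to a Mori fibre space. On its general fibre, $D$ restricts to an anticanonical divisor. By (T3), $D$ has a bounded, positive number of horizontal components. A subgroup of bounded index preserves one of them. Take the residue on its normalization and apply induction. ∎

Let $(F,\Delta_F)$ be a projective, geometrically integral klt Calabi–Yau pair over the function field of a smooth curve $C$. Let $r$ be its index, and let $\theta$ generate $H^0(r(K_F+\Delta_F))$. For $x\in C$ with local parameter $t$, define the *weight*
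$$w_x(\theta)=\min_E\frac{1+\frac1r\operatorname{ord}_E\big(\theta\otimes(dt/t)^r\big)}{\operatorname{ord}_Et},$$
where $E$ runs over the components of the fibre in a log resolution of a model. Integration in local coordinates gives
$$\int_{F_t}|\theta|^{2/r}=|t|^{2w_x(\theta)+o(1)}.$$
So weights are unchanged by pulling $\theta$ back to a finite cover of $F$, and they add in products. Under base change they are multiplied by the ramification index.

By the definition of the discriminant, $\sum_xw_x(\theta)\,x$ represents the moduli divisor. For projective $C$ we denote its degree by $h(F)$. It is nonnegative by [Amb].

**Lemma 5.2.** If $\dim F<n$ and $\Delta_F$ has standard coefficients, then $r$ and the denominator of $w_x(\theta)$ are bounded.

*Proof.* The index-one cover defined by $\theta$ is canonical with trivial canonical class [BF, Proposition 4.3]. The group $\mu_r$ acts faithfully on its volume form, so $r$ is bounded by Lemma 5.1. We replace $F$ by this cover.

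*Reduction to a basic variety.* Let $K$ be the fraction field of the henselization of $C$ at $x$. Its Galois group is $\widehat{\mathbb Z}$, so $\pi_1^{\text{ét}}(F_{K,\rm reg})\to\widehat{\mathbb Z}$ splits. A characteristic cover of $F_{\bar K}$ as in (T1) therefore descends to $K$.

By Lemma 2.1(a), after an extension of degree at most $n!$ this cover is a product of forms of its factors. It suffices to treat each factor. The abelian factor has bounded Betti numbers, so [FM, Theorem 3.1] bounds its denominator.

We may thus assume that $F$ is geometrically basic, of dimension $d$, with volume form $\omega$ of weight $w$.

*A good model.* Replace $C$ by an étale neighbourhood of $x$. By [HX, Theorem 2.12], there is a $\mathbb Q$-factorial dlt minimal model $(\mathcal Y,\mathcal Y_{x,\rm red})$ whose generic fibre is crepant birational to $F$. On it,
$$\operatorname{div}(\omega\wedge dt/t)+\mathcal Y_{x,\rm red}=w\,\mathcal Y_x .$$
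Let $m$ be divisible by all multiplicities of $\mathcal Y_x$, and let $\mathcal Y'$ be the normalized base change by $s^m=t$. Its special fibre $S$ is reduced, and $(\mathcal Y',S)$ is lc. The form $s^{-mw}\omega\wedge ds/s$ trivializes $K_{\mathcal Y'}+S$. The standard generator $g$ of $\mu_m$ multiplies this form by $\zeta=e^{-2\pi iw}$. We must bound the order of $\zeta$.

The variety $\mathcal Y'$ is klt, so $S$ is Gorenstein, and the residue of our form trivializes $\omega_S$. Moreover, $S$ is Du Bois, so $h^i(S,\mathcal O_S)=h^i(F,\mathcal O_F)$ [KK].

*A fixed point.* If $g^k$ has no fixed point on $S$, the Lefschetz formula [BFQ] gives
$$\sum_i(-1)^i\operatorname{tr}\big(g^k\mid H^i(S,\mathcal O_S)\big)=0.$$
If $d$ is odd, this sum is $1-\zeta^{-k}$ by Serre duality. So either $\zeta=1$ or $g$ has a fixed point.

If $d$ is even, all the cohomology lies in even degrees and has total dimension at most $d$. By Newton's identities, the sum cannot vanish for all $1\le k\le d$.

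We may therefore assume that $g^k$ fixes a point of $S$ for some $1\le k\le d$. Let $E$ be a component of $\mathcal Y_x$ through the image of that point. Slightly lowering the other boundary coefficients makes $(\mathcal Y,\mathcal Y_{x,\rm red})$ plt. The pullback is plt too, so the reduced preimage of $E$ is normal. Exactly one of its components, $T$, passes through the fixed point, and so $g^k$ preserves $T$. Lemma 5.1, applied to the residue on $T$, bounds the order of $\zeta^k$. ∎

**Corollary 5.3.** Let $(V,\Delta)$ be a projective klt Calabi–Yau pair of dimension $n$ with standard coefficients. Let $V\to W$ be a contraction onto a rationally connected variety, with $0<\dim W<n$. Then the induced pair $(W,D_W,\mathbf M)$ is generalized $\delta$-lc for some $\delta=\delta(n)>0$, and $W$ is bounded up to isomorphism in codimension one.

*Proof.* By the ACC for lc thresholds [HMX], the coefficients of $D_W$ lie in a fixed DCC set. A choice of $\theta$ on the generic fibre determines a representative of $\mathbf M$. On a smooth model where $\mathbf M$ descends, its coefficients are the weights computed on a general complete intersection curve. By Lemma 5.2, $p\mathbf M$ is b-Cartier for a bounded $p$. Apply (T6). ∎

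## 6. The fibred case

The next lemma is a standard consequence of boundedness of curves in the Siegel modular variety.

**Lemma 6.1.** Let $\mathcal A$ be an abelian variety over the function field of a complex projective curve. Suppose its monodromy on $H_1(\mathcal A_t,\mathbb Q)$ has no nonzero invariants. Then the order of its group of rational torsion points is bounded in terms of upper bounds for $\dim\mathcal A$ and $h(\mathcal A)$.

*Proof.* Replacing $\mathcal A$ by $(\mathcal A\times\mathcal A^\vee)^4$, we may assume it is principally polarized, of dimension $g$. Let $\Pi\subset\mathrm{Sp}_{2g}(\mathbb Z)$ be the monodromy group and $\Pi_3$ its level-three subgroup.

The corresponding cover of the curve maps to the Satake compactification of $A_{g,3}$. Its degree against the ample Hodge class is $[\Pi:\Pi_3]\,h(\mathcal A)$, which is bounded.

If this map is constant, then $\Pi_3=1$. Otherwise it has bounded degree onto a curve of bounded degree. Such curves form finitely many families. By generic topological triviality, the monodromy groups of their normalizations fall into finitely many conjugacy classes. These groups are finitely generated, and $\Pi_3$ has bounded index in one of them. So there are finitely many possibilities for $\Pi_3$ up to conjugacy.

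Hence the fixed group of $\Pi_3$ in $\mathbb R^{2g}/\mathbb Z^{2g}$ has a bounded number $b$ of components. On its identity component, the norm map of $\Pi/\Pi_3$ has connected, $\Pi$-fixed image, and is therefore zero. Every $\Pi$-fixed point is thus killed by $b\,[\Pi:\Pi_3]$. ∎

**Proposition 6.2.** Finite groups of automorphisms of basic varieties of dimension $n$ have bounded order.

*Proof.* It suffices to treat abelian groups $G$. Indeed, a maximal abelian normal subgroup of a finite $p$-group is self-centralizing. So a bound for abelian subgroups bounds both the primes and the Sylow subgroups.

Let $X$ be an equivariant $G\mathbb Q$-factorial terminalization of the basic variety. By Proposition 4.2, we may assume that $X$ has an equivariant 0-fibration. Choose $M$ in Lemma 4.1 effective and $G$-invariant.

Apply (T2) to the quotient by $G$ of $(X,\eta M)$, for small $\eta>0$, and normalize the resulting model in $\mathbb C(X)$. This replaces $X$ by a crepant model with canonical singularities on which the fibration is an equivariant contraction $f:X\to B$. By Lemma 2.1(b), $B$ is rationally connected. Let $N$ be the kernel of the action of $G$ on $B$.

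*Step 1: $G/N$ is bounded.* Put $V=X/G$, with its branch boundary, and $W=B/G$. Corollary 5.3 applies to $V\to W$.

Let $R=\sum(1-1/r_i)E_i$ be the branch divisor of $B\to W$. A prime divisor on $X$ dominating $E_i$ has multiplicity divisible by $r_i$ in the pullback of $E_i$. So the lc threshold over $E_i$ is at most $1/r_i$, that is, $R\le D_W$ (cf. [BF, Lemma 3.6]). In particular, $r_i\le1/\delta$.

Let $W'$ be a bounded model isomorphic to $W$ in codimension one, with a very ample divisor $H$ of bounded degree. The moduli divisor is pseudoeffective, so
$$R\cdot H^{\dim W-1}\le-K_{W'}\cdot H^{\dim W-1}.$$
The number of the $E_i$ is therefore bounded. Their inertia groups generate a subgroup of $G/N$ of order at most $\prod r_i$, which is bounded.

The remaining quotient of $G/N$ is a quotient of $H_1(W'_{\rm reg},\mathbb Z)$. This group is finite, because a resolution of $W'$ has $b_1=0$ and its exceptional divisors have independent classes. Its order is bounded because $W'$ lies in a bounded family.

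*Step 2: $N$ is bounded.* Let $F$ be the generic fibre of $f$, and put $\mathcal A=\operatorname{Aut}^0(F)$. By Theorem A in lower dimension, $N\cap\mathcal A$ has bounded index in $N$.

By [Kaw], $\mathcal A$ is an abelian variety isogenous to the Albanese variety of $F$. After a finite field extension there is a finite étale cover $\mathcal A\times F'\to F$, with $F'$ canonical and $K_{F'}\sim0$. Since $H^1(X,\mathcal O_X)=0$, Deligne's invariant cycle theorem on a resolution shows that the monodromy of $\mathcal A$ has no nonzero invariants.

Apply Corollary 5.3 to $X\to B$. Let $C$ be a general complete intersection curve of bounded degree in a bounded model $B'$. By the Lefschetz theorem, restriction to $C$ preserves the monodromy group. Additivity of weights and $h(F')\ge0$ give
$$h(\mathcal A|_C)\le h(F|_C)=\mathbf M_{B'}\cdot C\le-K_{B'}\cdot C,$$
which is bounded. Lemma 6.1 now bounds $|N\cap\mathcal A|$. ∎

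## 7. Proofs of Theorems A and B

*Proof of Theorem A.* We use induction on $n$, the case $n=0$ being trivial. By Proposition 6.2, finite groups acting faithfully on basic varieties of dimension at most $n$ have bounded order.

Take a characteristic cover $A\times\prod Y_i\to X$ as in (T1), with Galois group $H$. The lifts of the elements of $G$ form a finite group $\widetilde G$ with $\widetilde G/H=G$. By Lemma 2.1(a) and Minkowski's bound for finite subgroups of $\mathrm{GL}_{2n}(\mathbb Z)$, the translation subgroup $\widetilde G\cap A$ has bounded index in $\widetilde G$.

Replace $A$ by $A/(H\cap A)$. Then $|H|$ is bounded. The normal subgroups $H$ and $\widetilde G\cap A$ meet trivially, so they commute.

For $a\in\widetilde G\cap A$, the element $|H|a$ lies in the image of the endomorphism $\sum_{h\in H}h_*$ of $A$. This image is connected and commutes with $H$, so it maps into $\operatorname{Aut}^0(X)$. The elements $|H|a$ form a subgroup of index at most $|H|^{2n}$ in $\widetilde G\cap A$. ∎

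The proof also shows:

$(\ast)$ *$G$ has an abelian subgroup of bounded index generated by $2\dim X$ elements.*

*Proof of Theorem B.* By the index-one cover and (T1), the group $\Pi=\pi_1^{\rm orb}(X,\Delta)$ has a normal subgroup $\pi_1(A)$ of finite index, corresponding to a cover $A\times\prod Y_i$. Let $G$ be the Galois group.

By Theorem A, the normal subgroup $G\cap A$ has index at most $C(n)$. Its preimage in $\Pi$ is $\pi_1(A/(G\cap A))\cong\mathbb Z^{2q}$, where $q=\dim A$.

There are finitely many possible quotients $Q=\Pi/\mathbb Z^{2q}$. Each has finitely many integral representations of rank $2q$, by the Jordan–Zassenhaus theorem, and each $H^2(Q,\mathbb Z^{2q})$ is finite. So there are finitely many possibilities for $\Pi$.

Finally, a compact Kähler manifold with $c_1=0$ deforms to a projective one [BGL]. ∎

## 8. Log canonical pairs

**Lemma 8.1.** Let a finite group $G$ act faithfully on a projective variety $Y$. Let $Y\dashrightarrow S$ be an equivariant fibration with rationally connected general fibres of dimension $e$, and let $N$ be the kernel of the action on $S$. Then there are subgroups $G'\subset G$ and $Z\subset N$, of indices bounded in terms of $e$, such that $Z$ is central in $G'$ and generated by $e$ elements.

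*Proof.* Apply (T3) to a general fibre of an equivariant resolution. A subgroup of bounded index in $N$ embeds in $\mathrm{GL}_e(\mathbb C)$. Hence every subgroup of $N$ has a bounded number of generators. Also, every abelian subgroup has a subgroup of bounded index generated by $e$ elements. It remains to prove centrality, which we do by induction on $e$. The case $e=0$ is trivial.

Resolve and run an equivariant MMP over $S$. We obtain a Mori fibre space $Y\to Y_1$ over $S$, with terminal Fano generic fibre $\Phi$. Let $N_1$ be the kernel of the action on $Y_1$.

By (T3), for some bounded $m$ the divisor $-mK_\Phi$ is very ample and $E=H^0(\Phi,-mK_\Phi)$ has bounded dimension over $\mathbb C(Y_1)$. The group $G$ acts semilinearly on $E$, and $N_1$ acts linearly and faithfully. By Jordan's theorem and [BF, Lemma 2.6], $N_1$ has a characteristic abelian subgroup $A_1$ of bounded index. Passing to a subgroup of bounded index in $G$, we may assume that $G$ preserves every eigenspace $E_\alpha$ of $A_1$.

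The line $\det E_\alpha$ extends to a $G$-linearized line bundle $\mathcal L_\alpha$ on an equivariant resolution of $Y_1$. The group $N_1$ acts on it by a character $\psi_\alpha$, whose restriction to $A_1$ is $\alpha^{\dim E_\alpha}$. Thus
$$D=\{z\in N_1:\ \psi_\alpha(z)^{e!}=1\text{ for all }\alpha\}$$
has bounded order.

By induction, after shrinking $G$ again, there is $N'\subset N$ of bounded index with $[G,N']\subset N_1$. We claim that $[g,a]\in D$ for all $g\in G$ and $a\in N'$.

Put $c=\psi_\alpha([g,a])$, and let $U$ be the generic fibre over $S$ of the resolution of $Y_1$. On $H^i(U,\mathcal L_\alpha^k)$, the element $a$ acts linearly, with roots of unity as eigenvalues. The element $g$ permutes its eigenspaces, multiplying the eigenvalues by $c^{\pm k}$. So the order of $c^k$ divides the dimension of this space.

It follows that the order of $c$ divides $k\,\chi(U,\mathcal L_\alpha^k)$ for every $k$. This is a polynomial in $k$ of degree at most $e$, with linear coefficient $\chi(\mathcal O_U)=1$. An integer-valued polynomial of degree at most $e$ has coefficients in $\frac1{e!}\mathbb Z$. Hence $c^{e!}=1$, proving the claim.

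Each of the boundedly many generators of $N'$ thus has at most $|D|$ conjugates in $G$. So $G'=C_G(N')$ has bounded index, and $N'\cap G'$ is central in $G'$. ∎

**Theorem 8.2.** Let $Y$ be a projective $n$-fold admitting a generalized lc Calabi–Yau structure. Every finite $G\subset\operatorname{Aut}(Y)$ has a subgroup of bounded index that is nilpotent of class at most $2$ and all of whose subgroups are generated by $2n$ elements.

*Proof.* We run the reduction of [BF] equivariantly. Average the generalized structure over $G$, and pass to an equivariant dlt modification. Then $Y$ is klt and $-K_Y$ is pseudoeffective.

If $K_Y$ is also pseudoeffective, then $Y$ is K-trivial. Otherwise an equivariant $K_Y$-MMP, which is crepant for the Calabi–Yau structure, ends with a Mori fibre space. By (T5), its base again has a generalized lc Calabi–Yau structure, and we repeat.

We obtain an equivariant fibration $Y\dashrightarrow S$, with $S$ K-trivial of dimension $s\ge0$. Its general fibres are rationally connected, since they are birational to towers of klt Fano fibrations.

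By Lemma 8.1 and $(\ast)$, after passing to a subgroup of bounded index, $G$ has a central subgroup $Z$ with two properties:

* $Z$ is generated by $n-s$ elements;
* $Q=G/Z$ has a normal subgroup of bounded order whose quotient $\overline Q$ is abelian and generated by $2s$ elements.

The group $Q$ has boundedly many generators and a commutator subgroup of bounded order. So its centre has bounded index. Choose $2s$ central elements whose images generate the image of the centre in $\overline Q$. They generate an abelian subgroup of bounded index in $Q$.

The preimage of this subgroup in $G$ has class at most $2$. Each of its subgroups is generated by $(n-s)+2s\le2n$ elements. ∎

*Proof of Theorem C.* Put $\Pi=\pi_1^{\rm orb}(X,\Delta)$. Every finite quotient of $\Pi$ is the Galois group of a finite cover $Y\to X$ with effective crepant boundary $\Delta_Y$. The pair $(Y,\Delta_Y)$ is lc. Taking $-(K_Y+\Delta_Y)$ as nef part makes it generalized Calabi–Yau, so Theorem 8.2 applies to that quotient.

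By (T7), the finitely generated group $\Pi$ is residually finite. Choose a cofinal decreasing sequence of normal subgroups $\Pi_i$ of finite index. There are only finitely many subgroups of $\Pi$ of any given index. So a single subgroup $H$ of bounded index is the preimage of the subgroup given by Theorem 8.2 for infinitely many $\Pi/\Pi_i$.

Since $\bigcap\Pi_i=1$, the group $H$ has class at most $2$. Its normal core $H_0$ has bounded index, and every finite quotient of $H_0$ is generated by $2n$ elements. The same then holds for the abelianization of $H_0$, and hence for the nilpotent group $H_0$ itself. ∎

The same proof applies to projective klt pairs of any finite absolute coregularity, with [BF, Theorem 2] in place of (T7).
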